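\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathfrak{D}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Diffusive corrections to the kinetic equation of a dense\\ focusing Ablowitz--Ladik soliton gas}
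\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random multi-soliton solutions of the focusing Ablowitz--Ladik lattice with order $N$ solitons on order $N$ sites, at arbitrary density. The Zakharov--El kinetic equation describes such a gas to leading order. We determine the next order. For an inhomogeneous gas we find the $1/N$ correction to the mean density of states in closed form, with an error bound that is uniform in space and time. For a homogeneous gas we prove that the space-time correlations of mass and momentum obey, to relative order $1/N$, the linearized Navier--Stokes equation of generalized hydrodynamics. The diffusion operator is the one predicted by De Nardis, Bernard and Doyon, and the viscosity is strictly positive. The proofs combine the determinant representation of the solution with stochastic calculus for Poisson processes.
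\\[6pt]
\noindent{\bf AMS Subject Classification 2020:} 37K60; 37K40; 82C40; 82C70; 60G55; 60H07.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The focusing Ablowitz--Ladik (AL) lattice
\begin{equation}\label{AL}
\ii\frac{\mathrm d}{\mathrm dt}q_n=q_{n+1}-2q_n+q_{n-1}+|q_n|^2(q_{n+1}+q_{n-1}),\qquad n\in\Z,
\end{equation}
is the integrable discretization of the focusing cubic Schr\"odinger equation found in \cite{AL}. It conserves the mass $\sum_n\ln(1+|q_n|^2)$ and the momentum $\sum_n\Im(\bar q_nq_{n+1})$, and it has explicit solutions with any finite number of solitons. Our subject is the behavior of these solutions when the solitons are numerous and overlap.

Zakharov \cite{Z} proposed a kinetic equation for a dilute gas of solitons. El \cite{El} and El and Kamchatnov \cite{EK} extended it to dense gases, and it was later recognized as the Euler equation of generalized hydrodynamics (GHD); see \cite{BDE,Sp2}. Rigorous work on soliton gases has largely used Riemann--Hilbert methods, for deterministic gases \cite{GGJM,GGJMM} and for random ones \cite{GGMN,MP}. For \eqref{AL}, Chen, Fan, Wang, Yang and Zhang \cite{CFWYZ} constructed a deterministic gas with spectrum on two segments of the imaginary axis, expressed it as a Fredholm determinant, and found its large-space and large-time asymptotics. On the hydrodynamic side, Doyon \cite{Do2} used the tau function to locate the solitons of a dense Korteweg--de Vries (KdV) gas. For the Toda lattice, Aggarwal \cite{Ag} established the effective velocities, and Aggarwal and Nicoletti \cite{AN1,AN2} proved Gaussian current fluctuations and the Euler-scale limit. These hydrodynamic results describe means and covariances to leading order.

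The kinetic equation has no dissipation. A soliton is displaced at each collision, however, and the number of collisions fluctuates. This should produce diffusion at the next order. De Nardis, Bernard and Doyon \cite{DBD1,DBD2} predicted an exact formula for the diffusion operator of an integrable system; see also \cite{GHKV}. The prediction was later attributed to terms quadratic in the fluctuations of conserved quantities \cite{MDY,Do1}. H\"ubner, Biagetti, De Nardis and Doyon \cite{HBDD} argued that away from equilibrium the same order is governed by long-range correlations. The derivations of these formulas are not rigorous. Proofs at diffusive order exist for hard rods \cite{Sp1,BS,FO}, but we know of none for a nonlinear wave equation or an anharmonic lattice.

Here we give such a proof for \eqref{AL}. We keep the spectrum of \cite{CFWYZ}. In place of their norming constants, which all have size $1/N$, we take random ones whose logarithms are spread over an interval of length of order $N$. This produces a gas of finite density. No smallness of the density is assumed.

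\subsection{Main results}

Fix $1<\eta_1<\eta_2$ and let $I=[\ln\eta_1,\ln\eta_2]$. A soliton is a point $a=(\kappa,y)\in I\times\R$. Its eigenvalues are $\ii\e^{\pm\kappa}$, and $\e^y$ is proportional to its norming constant. The frequency and the two-body scattering kernel are
\[
\Omega(\kappa)=2\sinh\kappa,\qquad
T(\kappa,\kappa')=T_\kappa(\kappa')=2\ln\left|\frac{\sinh\frac{\kappa+\kappa'}2}{\sinh\frac{\kappa-\kappa'}2}\right|.
\]
For a finite configuration $\omega=\{(\kappa_j,y_j)\}$ with distinct $\kappa_j$, put
\begin{equation}\label{tau}
\tau(\omega)=\det(1-\ii\Psi),\qquad
\Psi_{jk}=\e^{(y_j+y_k)/2}\,\frac{\sqrt{\sinh\kappa_j\sinh\kappa_k}}{\sinh\frac{\kappa_j+\kappa_k}2}.
\end{equation}
For a real function $g$ on $I$, let $\omega^g=\{(\kappa_j,y_j+g(\kappa_j))\}$. Space and time act through the functions $g_{x,t}=-x\kappa-t\Omega$. The multi-soliton solution of \cite[Section 3.1]{CFWYZ} is
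\begin{equation}\label{q}
q_n(t)=\ii^{n+1}\e^{2\ii t}\frac{\mathrm d}{\mathrm dt}\arg\tau(\omega^{g_{n,t}}).
\end{equation}
Our basic observables are
\[
F(g)=\ln|\tau(\omega^g)|,\qquad Q_f(g)=\frac{\mathrm d}{\mathrm ds}F(g+sf)\Big|_{s=0}=\sum_jf(\kappa_j)w_j .
\]
The weight $w_j$ lies in $[0,1]$. For $g=g_{n,t}$ it is the fraction of soliton $j$ that lies to the right of site $n$ at time $t$, so $Q_f$ is the integrated density of states tested against $f$. We will check that
\begin{equation}\label{charges}
\sum_{k>n}\ln(1+|q_k(t)|^2)=2F(g_{n,t})-2F(g_{n+1,t}),\qquad
\sum_{k\ge n}\Im(\bar q_kq_{k+1})(t)=Q_\Omega(g_{n,t}).
\end{equation}

\begin{defn}
A \emph{profile} is a function $\nu=\varsigma^2$ on $I\times\R$, where $\varsigma$ is real, measurable and compactly supported, and is bounded together with its first three $y$-derivatives. The \emph{gas with profile $\nu$} is the solution \eqref{q} in which $\omega$ is a Poisson process with intensity $\mu=\nu(\kappa,y/N)\dd\kappa\dd y$.
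\end{defn}

The leading order is described by the following functions of $\kappa$. Put $A(\kappa,h)=\int_{-h}^\infty\nu(\kappa,y)\dd y$, and let $H=H_g$ be the unique solution of
\begin{equation}\label{euler}
H+TM=g,\qquad M(\kappa)=A(\kappa,H(\kappa));
\end{equation}
see Appendix \ref{appB}. Equations of this type appear in \cite{HD} as a quadrature for GHD. Define the occupation function, its slope and the dressing operation by
\[
\vartheta=\partial_hA(\cdot,H),\qquad \vartheta_h=\partial_h^2A(\cdot,H),\qquad f^{\dr}=(1+T\vartheta)^{-1}f .
\]
The dressed kernel $T^{\dr}(\cdot,\kappa)=(T_\kappa)^{\dr}$ is symmetric. Set
\[
\gamma=\kappa^{\dr}>0,\qquad v=-\Omega^{\dr}/\gamma,\qquad \rho=\vartheta\gamma .
\]
For $g=g_{x,t}$ we have $\partial_xH=-\gamma$ and $\partial_tH=\gamma v$. Hence the density $\rho=-\partial_xM$ and the flux $j=\partial_tM=\rho v$ satisfy
\begin{equation}\label{kinetic}
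\partial_t\rho+\partial_xj=0,\qquad (\kappa-T\rho)\,j+\rho\,(\Omega+Tj)=0 .
\end{equation}
This is the Zakharov--El kinetic equation. The next order involves
\begin{equation}\label{psi}
R(\kappa)=\int T(\kappa,\kappa')\vartheta(\kappa')T^{\dr}(\kappa',\kappa)\dd\kappa',\qquad
\sigma^2(\kappa)=\int T^{\dr}(\kappa,\kappa')^2M(\kappa')\dd\kappa',
\end{equation}
and $\psi=\frac12(\vartheta R+\vartheta_h\sigma^2)$. Our first result corrects \eqref{kinetic}.

\begin{theorem}\label{thm1}
Let $f$ be bounded and measurable. As $N\to\infty$, uniformly over all measurable $g$,
\begin{equation}\label{mean}
\E\, Q_f(Ng)=N\int fM\dd\kappa+\int f^{\dr}\psi\dd\kappa+\oo(N^{-1/4}).
\end{equation}
In particular, uniformly in $n\in\Z$ and $t\in\R$, with the right-hand side evaluated at $g_{(n+1/2)/N,\,t}$,
\begin{equation}\label{meanmass}
\E\sum_{k>n}\ln(1+|q_k(Nt)|^2)=2N\int\kappa M\dd\kappa+2\int\gamma\psi\dd\kappa+\oo(N^{-1/4}).
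\end{equation}
Let $M^N=M+N^{-1}(1+\vartheta T)^{-1}\psi$, so that the two terms in \eqref{mean} add up to $N\int fM^N$. Then $\rho^N=-\partial_xM^N$ and $j^N=\partial_tM^N$ satisfy $\partial_t\rho^N+\partial_xj^N=0$ and
\begin{equation}\label{kinetic1}
(\kappa-T\rho^N)\,j^N+\rho^N(\Omega+Tj^N)=\frac{\gamma}{N}(\partial_t+v\partial_x)\psi+\oo(N^{-2}).
\end{equation}
\end{theorem}

We will see that $N\sigma^2(\kappa)$ is the variance of the total phase shift of a soliton with parameter $\kappa$. It depends on the whole gas to the right of $x$, in line with the role that \cite{HBDD} assigns to long-range correlations.

We next expand the covariance. A tilde marks quantities associated with a second function $\tilde g$. Let
\[
H_1=\tfrac12\bigl(R-T(\vartheta_h\sigma^2)\bigr)^{\dr},\qquad
B(\kappa;h,\tilde h)=\int(y+h)_+(y+\tilde h)_+\,\nu(\kappa,y)\dd y .
\]

\begin{theorem}\label{thm2}
Uniformly for $g,\tilde g$ in a bounded subset of $L^\infty(I)$,
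\begin{align}
\Cov\bigl(F(Ng),F(N\tilde g)\bigr)
={}&N^3\!\int B\dd\kappa+N^2\!\int\Bigl(H_1\partial_hB+\tilde H_1\partial_{\tilde h}B+\tfrac12\sigma^2\partial_h^2B+\tfrac12\tilde\sigma^2\partial_{\tilde h}^2B\Bigr)\dd\kappa\notag\\
&+\frac{N^2}2\iint T^{\dr}\,\tilde T^{\dr}\,m(\kappa)m(\kappa')\dd\kappa\dd\kappa'+\oo(N^{7/4}),\label{cov}
\end{align}
where $m=\min(M,\tilde M)$, and $B$ and its derivatives are evaluated at $(\kappa;H,\tilde H)$.
\end{theorem}

Transport coefficients are defined in states that do not vary in space and time.

\begin{defn}\label{homog}
The gas is \emph{homogeneous} on a bounded set $\mathcal U\subset L^\infty(I)$ if there are a function $\vartheta$ and open intervals $J_\kappa$ such that $\nu(\kappa,\cdot)=\vartheta(\kappa)$ on $J_\kappa$, and $-H_g(\kappa)\in J_\kappa$ for all $g\in\mathcal U$ and $\kappa\in I$.
\end{defn}

Every bounded $\vartheta\ge0$ occurs, on as large a set $\mathcal U$ as we wish. Indeed, take $\zeta\in C_c^\infty(\R)$ equal to $1$ on $[-L,L]$, put $c=\int_0^\infty\zeta^2$, and let $\nu(\kappa,y)=\vartheta(\kappa)\zeta(y-c(T\vartheta)(\kappa))^2$. Then $H_g=g^{\dr}-cT\vartheta$ whenever $\|g^{\dr}\|_\infty<L$.

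In a homogeneous gas, $\gamma$, $v$, $\rho$ and $T^{\dr}$ do not depend on $g\in\mathcal U$. Write $\langle\phi_1,\phi_2\rangle_\rho=\int\phi_1\phi_2\rho\dd\kappa$. The diffusion operator of \cite{DBD1,DBD2}, for particles with classical statistics, is the bounded symmetric operator $\D\ge0$ on $L^2(\rho)$ given by
\begin{equation}\label{DBD}
\langle\phi,\D\phi\rangle_\rho=\frac12\iint\rho\rho'\,|v-v'|\,(T^{\dr})^2\Bigl(\frac{\phi}{\gamma}-\frac{\phi'}{\gamma'}\Bigr)^2\dd\kappa\dd\kappa' .
\end{equation}
The linearized Navier--Stokes equation of GHD is
\begin{equation}\label{NS}
\partial_tu+v\,\partial_xu=\frac1{2N}\D\,\partial_x^2u .
\end{equation}
For a conserved quantity with $f^{\dr}=\pm\phi$, it predicts the correlation function $S_N[\phi](\cdot,t)$, the distribution in $x$ defined by
\[
\int\e^{-\ii px}S_N[\phi](x,t)\dd x=\Bigl\langle\phi,\exp\Bigl(-\ii ptv-\frac{p^2|t|}{2N}\D\Bigr)\phi\Bigr\rangle_\rho .
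\]
The mass corresponds to $\phi=2\gamma$ and the momentum to $\phi=\gamma v$. For test functions $G(x)$ and $G(x,t)$ respectively, put
\[
\mathfrak m(G,t)=\sum_nG(\tfrac nN)\ln(1+|q_n(Nt)|^2),\qquad
\mathfrak p(G)=\int\sum_nG(\tfrac{n+1/2}N,t)\Im(\bar q_nq_{n+1})(Nt)\dd t .
\]
The following is our main result.

\begin{theorem}\label{thm3}
Suppose that the gas is homogeneous on $\mathcal U$, and let $U\subset\R^2$ be an open set with $g_{x,t}\in\mathcal U$ for all $(x,t)\in U$.
\begin{itemize}
\item[\rm(1)] Uniformly for $g,\tilde g\in\mathcal U$, with $d=(g-\tilde g)^{\dr}$,
\begin{equation}\label{covhom}
\Cov\bigl(F(Ng),F(N\tilde g)\bigr)=N^3W_0(d)+N^2W_1(d)+P_N(g,\tilde g)+\oo(N^{7/4}),
\end{equation}
where $P_N$ is a polynomial of total degree at most three and
\[
W_0(d)=\frac1{12}\int\vartheta|d|^3\dd\kappa,\qquad W_1(d)=\frac18\iint\vartheta\vartheta'(T^{\dr})^2|d|\,|d'|\dd\kappa\dd\kappa' .
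\]
\item[\rm(2)] If $G,\tilde G\in C_c^\infty(\R)$ and the sets $\operatorname{supp}G\times\{t\}$ and $\operatorname{supp}\tilde G\times\{\tilde t\}$ lie in $U$, then
\[
\Cov\bigl(\mathfrak m(G,t),\mathfrak m(\tilde G,\tilde t)\bigr)=N\iint G(x)\tilde G(\tilde x)\,S_N[2\gamma](x-\tilde x,t-\tilde t)\dd x\dd\tilde x+\oo(N^{-1/4}).
\]
\item[\rm(3)] If $G,\tilde G\in C_c^\infty(U)$, then
\[
\Cov\bigl(\mathfrak p(G),\mathfrak p(\tilde G)\bigr)=N\int_{\R^4} G(x,t)\tilde G(\tilde x,\tilde t)\,S_N[\gamma v](x-\tilde x,t-\tilde t)\dd x\dd t\dd\tilde x\dd\tilde t+\oo(N^{-1/4}).
\]
Unless $\vartheta=0$ almost everywhere, the viscosity is strictly positive:
\begin{equation}\label{visc}
\langle\gamma v,\D\gamma v\rangle_\rho=\frac12\iint\rho\rho'\,|v-v'|^3(T^{\dr})^2\dd\kappa\dd\kappa'>0 .
\end{equation}
\end{itemize}
\end{theorem}

The covariances in (2) and (3) have order $N$. The operator $\D$ contributes at order one, so the error terms resolve it. Since
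\[
\int x^2S_N[\phi](x,t)\dd x=t^2\langle v\phi,v\phi\rangle_\rho+\frac{|t|}N\langle\phi,\D\phi\rangle_\rho,
\]
the number \eqref{visc} is the rate of diffusive spreading of momentum on top of the ballistic spreading. The rest of the Onsager form \eqref{DBD} is contained in \eqref{covhom}: by Lemma \ref{second} below, the second variation in an arbitrary direction $f$ yields $S_N[f^{\dr}]$.

Our statements about correlations concern macroscopic test functions and times of order $N$. We do not prove pointwise decay of current correlations, and we do not treat spectra off the imaginary axis.

The proofs do not use steepest descent. Adding a soliton $(\kappa,y)$ increases $\ln|\tau|$ by roughly $(y+h(\kappa))_+$, where the phase $h$ depends on the other solitons. The Mecke formula turns this into an exact equation for $h$ with two error terms. One is a Skorokhod integral, which carries the fluctuations. The other is a Taylor remainder of order one, which depends on the unknown microscopic structure of the gas. We compute its mean without describing that structure, because a translation of all phases by $o(\sqrt N)$ barely changes the law of $\omega$. The Poincar\'e inequality then shows that only the first two Poisson chaoses matter. Thus the quadratic fluctuations of \cite{MDY,Do1} account for all of the diffusion in this model.

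Section \ref{sec2} collects the deterministic facts about $\tau$. Sections \ref{sec3} and \ref{sec4} contain the asymptotic analysis of the phase and of the covariance. The theorems are proved in Section \ref{sec5}. The two appendices record the Poisson calculus we use and the properties of \eqref{euler}.

\paragraph{Notations}
\begin{itemize}
\item $T$ also denotes the integral operator on $I$ with kernel $T(\kappa,\kappa')$, and functions of $\kappa$ act by multiplication. In a double integral, a prime indicates evaluation at $\kappa'$.
\item $\|\cdot\|_p$ is the $L^p$ norm of a random variable. Norms in $\kappa$ are written $\|\cdot\|_{L^p(I)}$. Note that $\sup_\kappa\|T_\kappa\|_{L^p(I)}<\infty$ for every finite $p$.
\item $\F(\omega)=\ln|\tau(\omega)|$, and $D_aX(\omega)=X(\omega\cup\{a\})-X(\omega)$. The symbols $\delta$, $I_1$ and $I_2$ denote the Poisson integrals of Appendix \ref{appA}.
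\end{itemize}

\section{The soliton gas solution and its tau function}\label{sec2}

Let $S$ be the shift on the Hardy space of the unit disc, and let $\mathbf 1$ be the constant function. For $z=\e^{-\kappa}$ put $e_\kappa(\zeta)=\sqrt{1-z^2}/(1-z\zeta)$. Then $\|e_\kappa\|=1$, $S^*e_\kappa=ze_\kappa$, and $\langle u,e_\kappa\rangle=\sqrt{1-z^2}\,u(z)$. The matrix $\Psi$ is the Gram matrix of the vectors $\e^{y_j/2}e_{\kappa_j}$, so
\[
\tau(\omega)=\det(1-\ii\K(\omega)),\qquad \K(\omega)=\sum_j\e^{y_j}\langle\cdot,e_{\kappa_j}\rangle e_{\kappa_j}\ge0 .
\]
In particular $\tau\ne0$. Cauchy's determinant formula gives
\begin{equation}\label{subset}
\tau(\omega)=\sum_{J}(-\ii)^{|J|}\exp\Bigl(\sum_{j\in J}y_j-\sum_{j<k\in J}T(\kappa_j,\kappa_k)\Bigr),
\end{equation}
where $J$ runs over all sets of indices.

\subsection{The multi-soliton solution}

The next proposition is classical \cite{Hi,CFWYZ}. We include a short proof to fix the normalizations.

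\begin{prop}\label{bilinear}
The function \eqref{q} solves \eqref{AL}, and \eqref{charges} holds.
\end{prop}

\begin{proof}
Write $\K_n$ and $\tau_n$ for $\K$ and $\tau$ at $\omega^{g_{n,t}}$, and put $u_n=\partial_t\arg\tau_n$. Then $\K_n=S^*\K_{n-1}=\K_{n-1}S$ and $\partial_t\K_n=\K_{n+1}-\K_{n-1}$. Let $\K=\K_{n-1}$ and
\[
\alpha=\langle(1+\K^2)^{-1}\mathbf 1,\mathbf 1\rangle,\qquad \beta=\langle\K(1+\K^2)^{-1}\mathbf 1,\mathbf 1\rangle .
\]
Since $\K_{n+1}=S^*\K S$, Cramer's rule gives $\tau_{n+1}/\tau_{n-1}=\alpha+\ii\beta$. Next,
\[
\K_n^2=\K SS^*\K=\K^2-\langle\cdot,\K\mathbf 1\rangle\K\mathbf 1,
\]
so $|\tau_n|^2=\alpha|\tau_{n-1}|^2$. Cyclicity of the trace and the formula for the inverse of a rank-one perturbation give
\[
u_n=\Tr\bigl[(1+\K_n^2)^{-1}(\K-\K_nS)\bigr]=\Tr\bigl[(1-SS^*)\K(1+\K_n^2)^{-1}\bigr]=\beta/\alpha .
\]
Therefore $\tau_{n+1}\bar\tau_{n-1}=|\tau_n|^2(1+\ii u_n)$.

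Differentiating the argument of this identity gives $\partial_tu_n=(1+u_n^2)(u_{n+1}-u_{n-1})$, which is \eqref{AL} for $q_n=\ii^{n+1}\e^{2\ii t}u_n$. Taking the modulus gives, with $F_n=\ln|\tau_n|$,
\begin{equation}\label{localmass}
\ln(1+|q_n|^2)=2(F_{n+1}-2F_n+F_{n-1}).
\end{equation}
We have $\partial_t\ln(1+u_n^2)=2u_nu_{n+1}-2u_{n-1}u_n$, and all these quantities decay exponentially as $n\to+\infty$. Hence
\begin{equation}\label{localmom}
\Im(\bar q_nq_{n+1})=u_nu_{n+1}=\partial_t(F_{n+1}-F_n).
\end{equation}
Summing \eqref{localmass} and \eqref{localmom} proves \eqref{charges}.
\end{proof}

\subsection{Adding one soliton}

For $\kappa$ different from all $\kappa_j$, define the \emph{phase}
\begin{equation}\label{phase}
h(\kappa)=h(\kappa;\omega)=\F(\omega^{-T_\kappa})-\F(\omega).
\end{equation}
For $c\in[0,1]$ let $L_c(s)=\frac12\ln(1+2c\,\e^s+\e^{2s})$. Direct calculation gives $L_c(s)-L_c(-s)=s$, $0\le L_c'\le1$, and
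\begin{equation}\label{Lbounds}
0\le L_c(s)-s_+\le\e^{-|s|},\qquad |L_c'(s)-1_{s>0}|\le\e^{-|s|},\qquad 0\le L_c''(s)\le3\e^{-|s|}.
\end{equation}
In particular,
\begin{equation}\label{Lzero}
\int_\R\bigl(L_c'(s)-1_{s>0}\bigr)\dd s=0 .
\end{equation}

\begin{prop}\label{insert}
Let $a=(\kappa,y)$ and $a'=(\kappa',y')$.
\begin{itemize}
\item[\rm(a)] $\F$ is a smooth convex function of $(y_j)$.
\item[\rm(b)] $D_a\F=L_c(y+h(\kappa))$, where $c=c(\kappa;\omega)\in[0,1]$ does not depend on $y$.
\item[\rm(c)] $h(\kappa)\le1$ and $|D_{a'}h(\kappa)|\le T(\kappa,\kappa')+1$.
\end{itemize}
\end{prop}

\begin{proof}
By the Cauchy--Binet formula, $|\tau|^2=\det(1+\Psi^2)$ is the sum of the squares of all minors of $\Psi$. Each square is a nonnegative multiple of the exponential of a linear function of $(y_j)$. This proves (a).

Adding $a$ is a rank-one perturbation of $\K$. It multiplies $\tau$ by $1-\ii\e^yX$, where
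\[
X=\langle(1-\ii\K)^{-1}e_\kappa,e_\kappa\rangle=\int_{[0,\infty)}\frac{1+\ii s}{1+s^2}\,\pi(\mathrm ds)
\]
and $\pi$ is the spectral measure of $\K$ at $e_\kappa$. Comparison with \eqref{subset} shows that $X=\tau(\omega^{-T_\kappa})/\tau(\omega)$, so $|X|=\e^{h(\kappa)}$. Part (b) follows with $c=\Im X/|X|$.

For (c), consider
\[
X_+=\int\frac{\pi(\mathrm ds)}{1+s}=\sup_{u\ne0}\frac{(1-z^2)|u(z)|^2}{\|u\|^2+\sum_j\e^{y_j}(1-z_j^2)|u(z_j)|^2}\le1,\qquad z_j=\e^{-\kappa_j}.
\]
We have $|X|\ge(\Re X+\Im X)/\sqrt2\ge X_+/\sqrt2$ and $|X|\le\int(1+s^2)^{-1/2}\pi(\mathrm ds)\le\sqrt2X_+$. Adding $a'$ does not increase $X_+$. For a lower bound, multiply $u$ by the Blaschke factor that vanishes at $\e^{-\kappa'}$. The new term in the denominator then vanishes, the other terms do not increase, and the numerator is multiplied by $\e^{-T(\kappa,\kappa')}$. Hence $-T(\kappa,\kappa')\le D_{a'}\ln X_+\le0$, and (c) follows.
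\end{proof}

Put $w(a;\omega)=L_c'(y+h(\kappa;\omega))$. By (b), the weights in $Q_f$ at $g=0$ are
\begin{equation}\label{weights}
w_j=\frac{\partial\F}{\partial y_j}=w(a_j;\omega\setminus\{a_j\})\in[0,1],\qquad a_j=(\kappa_j,y_j).
\end{equation}

\section{Large-$N$ asymptotic analysis of the phase}\label{sec3}

In this section, constants depend only on $I$, on the bounds for $\varsigma$ and its derivatives, and on a bound for the diameter of the support of $\varsigma(\kappa,\cdot)$. The location of that support may depend on $\kappa$ in any measurable way. The process $\omega^{Ng}$ is the gas with profile $\nu(\kappa,y-g(\kappa))$, which has the same constants. We may therefore take $g=0$, and every estimate will hold uniformly in $g$ and in $\kappa\in I$. We write $Q_f=Q_f(0)$ and
\[
\xi(\kappa)=h(\kappa)-NH(\kappa).
\]

\subsection{The auxiliary functions}

Let $V_\kappa(\omega)=\frac{\mathrm d^2}{\mathrm ds^2}\F(\omega^{sT_\kappa})\big|_{s=0}$. Taylor's formula applied to \eqref{phase} gives
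\begin{equation}\label{taylor}
h(\kappa)=-Q_{T_\kappa}+\mathcal E(\kappa),\qquad \mathcal E(\kappa)=\int_0^1(1-s)V_\kappa(\omega^{-sT_\kappa})\dd s .
\end{equation}

\begin{lemma}\label{hess}
For every $s\in\R$ we have $\|V_\kappa(\omega^{sT_\kappa})\|_2\le C$. Consequently $\|\mathcal E(\kappa)\|_2\le C$.
\end{lemma}

\begin{proof}
We use only that the density of the intensity is bounded. This property survives translation, so we take $s=0$. Put $b(a;\omega)=\exp(-\frac12|y+h(\kappa_a;\omega)|)$ for $a=(\kappa_a,y)$. The Hessian of $\F$ is positive semidefinite, and by \eqref{Lbounds} its diagonal entries are at most $3b(a_j;\omega\setminus\{a_j\})^2$. Hence
\[
0\le V_\kappa\le3\Bigl(\sum_jT_\kappa(\kappa_j)\,b(a_j;\omega\setminus\{a_j\})\Bigr)^2 .
\]
Expand the fourth power of the sum and apply the multivariate Mecke formula \eqref{mecke}. We obtain finitely many terms of the form
\[
\E\int\prod_{i=1}^k\Bigl[T_\kappa(\kappa_i)\,b\bigl(a_i;\omega\cup\{a_l\}_{l\ne i}\bigr)\Bigr]^{m_i}\mu(\mathrm da_1)\cdots\mu(\mathrm da_k),\qquad m_i\ge1,\quad\sum_i m_i=4 .
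\]
Let $\Theta_i=1+\sum_{l\ne i}(T(\kappa_i,\kappa_l)+1)$. By Proposition \ref{insert}(c), the $i$-th factor $b$ is at most $\exp(-\frac12(|y_i+h(\kappa_i;\omega)|-\Theta_i)_+)$, which does not involve the other $y_l$. Integrating in all $y_i$ bounds the term by $C\int\prod_iT_\kappa(\kappa_i)^{m_i}\Theta_i\dd\kappa_1\cdots\mathrm d\kappa_k$. This is bounded by H\"older's inequality.
\end{proof}

By \eqref{Lbounds}, \eqref{Lzero} and the Lipschitz continuity of $\nu$ in $y$,
\[
\int w(\kappa,y;\omega)\,\nu(\kappa,y/N)\dd y=NA(\kappa,h(\kappa)/N)+\oo(N^{-1})
\]
for every $\omega$. Let $f$ be bounded, or equal to some $T_\kappa$. Then \eqref{weights} and the definition \eqref{skor} of the Skorokhod integral give
\begin{equation}\label{Qexact}
Q_f=\delta(fw)+N\int f(\kappa')A(\kappa',h(\kappa')/N)\dd\kappa'+\oo(N^{-1}).
\end{equation}
Insert this in \eqref{taylor} and use $H=-TM$. The result is the basic equation
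\begin{equation}\label{basic}
\xi+T\bigl[NA(\cdot,H+\xi/N)-NM\bigr]=-\delta(T_\kappa w)+\mathcal E+\oo(N^{-1}).
\end{equation}

\subsection{Linearization}

Let $\chi(a)=1\{y+NH(\kappa)>0\}$ for $a=(\kappa,y)$, and define
\begin{equation}\label{Z}
Z(\kappa)=-I_1\bigl(T^{\dr}(\kappa,\cdot)\chi\bigr).
\end{equation}
Since $\int\chi\,\nu(\kappa,y/N)\dd y=NM(\kappa)$, we have $\E Z^2=N\sigma^2$. Also $\|Z\|_4\le C\sqrt N$ by \eqref{fourth}.

\begin{prop}\label{linear}
We have $\|\xi(\kappa)-Z(\kappa)\|_2\le CN^{1/4}$. Consequently
\begin{equation}\label{moments}
\E\xi^2=N\sigma^2+\oo(N^{3/4}),\qquad \E\min(|\xi|^3,N\xi^2)\le CN^{3/2}.
\end{equation}
\end{prop}

\begin{proof}
Split $\delta(T_\kappa w)=Y(\kappa)+Y_1(\kappa)$, with $Y=I_1(T_\kappa\chi)$ and $Y_1=\delta(T_\kappa(w-\chi))$. Then $\|Y\|_4\le C\sqrt N$ and $Y^{\dr}=-Z$.

We estimate $Y_1$ by the isometry \eqref{iso}. For the diagonal term, \eqref{Lbounds} gives
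\[
\int(w-\chi)^2\,\nu(\kappa',y/N)\dd y\le C\bigl(1+\min(|\xi(\kappa')|,N)\bigr).
\]
For the other term, let $a=(\kappa',y')$ and $b=(\kappa'',y'')$. By \eqref{Lbounds} and Proposition \ref{insert}(c),
\[
|D_bw(a)|\le2\exp\bigl(-(|y'+h(\kappa')|-T(\kappa',\kappa'')-1)_+\bigr),
\]
whatever the value of $y''$. Therefore $\iint|D_bw(a)D_aw(b)|\dd y'\dd y''\le C(1+T(\kappa',\kappa''))^2$. It follows that
\begin{equation}\label{Y1}
\E Y_1(\kappa)^2\le C+C\sup_{\kappa'}\E\min(|\xi(\kappa')|,N).
\end{equation}

The bracket in \eqref{basic} equals $\hat\vartheta\xi$, where the random secant slope $\hat\vartheta$ satisfies $0\le\hat\vartheta\le C$ and $|\hat\vartheta-\vartheta|\le C|\xi|/N$. The resolvent bound \eqref{resolvent} holds for every such function. It gives $|\xi|\le\Xi+\Xi_1$, where
\[
\Xi=|Y|+C\|Y\|_{L^2(I)},\qquad \Xi_1=C+|Y_1|+|\mathcal E|+C\|Y_1\|_{L^2(I)}+C\|\mathcal E\|_{L^2(I)} .
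\]
Here $\|\Xi\|_4\le C\sqrt N$. By \eqref{Y1} and Lemma \ref{hess}, we first get $\|\Xi_1\|_2\le C\sqrt N$, and hence $\|\xi\|_2\le C\sqrt N$. A second use of \eqref{Y1} improves this to $\|Y_1\|_2+\|\Xi_1\|_2\le CN^{1/4}$. Now
\[
|\hat\vartheta\xi-\vartheta\xi|\le C\min(\xi^2/N,|\xi|)\le C(\Xi^2/N+\Xi_1).
\]
So \eqref{basic} says that $(1+T\vartheta)\xi+Y$ is $\oo(N^{1/4})$ in $L^2$, uniformly in $\kappa$. Applying $(1+T\vartheta)^{-1}$ proves the first claim. The estimates \eqref{moments} follow, since $\min(|\xi|^3,N\xi^2)\le8|Z|^3+4N(\xi-Z)^2$.
\end{proof}

\subsection{The term of order one}

\begin{prop}\label{orderone}
We have $\E\,\mathcal E=\frac12R+\oo(N^{-1/4})$ and $\E\xi=H_1+\oo(N^{-1/4})$.
\end{prop}

\begin{proof}
Expand $A$ to second order. The remainder is at most $C\min(|\xi|^3/N^2,\xi^2/N)$, so \eqref{moments} gives
\begin{equation}\label{EA}
\E\bigl[NA(\cdot,H+\xi/N)\bigr]=NM+\vartheta\,\E\xi+\tfrac12\vartheta_h\sigma^2+\oo(N^{-1/4}).
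\end{equation}
Skorokhod integrals have mean zero, so \eqref{basic} yields
\begin{equation}\label{Exi}
(1+T\vartheta)\E\xi=\E\,\mathcal E-\tfrac12T(\vartheta_h\sigma^2)+\oo(N^{-1/4}).
\end{equation}
Thus the second claim follows from the first. By Lemma \ref{hess}, \eqref{Exi} already shows that $\E\xi=\oo(1)$. With \eqref{Qexact} and \eqref{EA}, this gives, uniformly in $g$,
\begin{equation}\label{rough}
\E\,Q_{T_\kappa}(Ng)=N\int T_\kappa M_g\dd\kappa'+\oo(1).
\end{equation}

Fix $\kappa$ and put $\Phi(s)=\E\,Q_{T_\kappa}(sT_\kappa)$, so that $\Phi'(s)=\E V_\kappa(\omega^{sT_\kappa})$. Apply \eqref{rough} with $g=0$ and with $g=sT_\kappa/N$. The expansion \eqref{perturb} and the definition of $R$ give
\begin{equation}\label{secant}
\Phi(s)-\Phi(0)=sR(\kappa)+\oo(1+s^2/N).
\end{equation}
On the other hand, $\Phi'$ varies slowly. The intensities of $\omega$ and $\omega^{sT_\kappa}$ satisfy
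\[
\iint\Bigl[\varsigma\Bigl(\kappa',\frac{y-sT_\kappa(\kappa')}N\Bigr)-\varsigma\Bigl(\kappa',\frac yN\Bigr)\Bigr]^2\dd y\dd\kappa'\le\frac{Cs^2}N .
\]
By \eqref{hellinger} and Lemma \ref{hess}, it follows that
\begin{equation}\label{slow}
|\Phi'(s)-\Phi'(0)|\le C|s|N^{-1/2}.
\end{equation}
Taking $s=N^{1/4}$ in \eqref{secant} and using \eqref{slow} on $[0,s]$, we obtain $\Phi'(0)=R(\kappa)+\oo(N^{-1/4})$. Finally $\E\,\mathcal E(\kappa)=\int_0^1(1-s)\Phi'(-s)\dd s$, and \eqref{slow} proves the first claim.
\end{proof}

\section{Large-$N$ asymptotic analysis of the covariance}\label{sec4}

Now let $g$ range over a bounded subset of $L^\infty(I)$. Put
\[
h_g(\kappa)=Ng(\kappa)+h(\kappa;\omega^{Ng}),\qquad \xi=h_g-NH_g,\qquad \chi(a)=1\{y+NH_g(\kappa)>0\},
\]
and define $Z$ by \eqref{Z}. Propositions \ref{linear} and \ref{orderone} hold with these definitions. Moreover $D_aF(Ng)=L_c(y+h_g(\kappa))$ and $h_g\le CN$.

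\subsection{Reduction to two chaoses}

Define the deterministic kernels
\[
k_1(a)=\E D_aF(Ng),\qquad k_2(a,a')=-T^{\dr}(\kappa,\kappa')\chi(a)\chi(a').
\]

\begin{prop}\label{chaos}
Write $F(Ng)=\E F(Ng)+I_1(k_1)+\frac12I_2(k_2)+\mathcal R$. Then $\mathcal R$ is orthogonal to the first chaos, and $\|\mathcal R\|_2\le CN^{3/4}$.
\end{prop}

\begin{proof}
By \eqref{Lbounds},
\[
D_aF(Ng)=(y+NH)_++\chi(a)\xi(\kappa)+r(a),\qquad |r(a)|\le(|\xi|-|y+NH|)_++\e^{-|y+h_g|}.
\]
Since $\frac12D_aI_2(k_2)=\chi(a)Z(\kappa)$, we have
\[
D_a\mathcal R=\chi(a)\bigl(\xi-Z-\E\xi\bigr)+r(a)-\E r(a).
\]
This has mean zero, which is the orthogonality statement. The measure $\mu$ has mass $\oo(N)$, so Proposition \ref{linear} gives $\E\int\chi(\xi-Z-\E\xi)^2\dd\mu\le CN^{3/2}$. The variable $y$ ranges over an interval of length $\oo(N)$, so \eqref{moments} gives
\[
\E\int r^2\dd\mu\le C\int\E\bigl[1+\min(|\xi|^3,N\xi^2)\bigr]\dd\kappa\le CN^{3/2}.
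\]
The Poincar\'e inequality \eqref{poincare} completes the proof.
\end{proof}

\subsection{The first chaos}

\begin{prop}\label{first}
The integral $\int k_1\tilde k_1\dd\mu$ equals the first line of the right-hand side of \eqref{cov}, up to $\oo(N^{7/4})$.
\end{prop}

\begin{proof}
By \eqref{Lbounds}, $k_1(a)-\E(y+h_g(\kappa))_+$ is nonnegative, and its integral in $y$ is at most $2$. On the support of $\mu$ we have $0\le k_1,\tilde k_1\le CN$. Hence
\[
\int k_1\tilde k_1\dd\mu=N^3\int\E B\bigl(\kappa;H+\xi/N,\tilde H+\tilde\xi/N\bigr)\dd\kappa+\oo(N),
\]
where $\tilde\xi$ is computed from an \emph{independent} copy of $\omega$. The second derivatives of $B$ are
\begin{equation}\label{d2B}
\partial_h^2B=\nu(\kappa,-h)(\tilde h-h)_+,\qquad \partial_{\tilde h}^2B=\nu(\kappa,-\tilde h)(h-\tilde h)_+,\qquad \partial_h\partial_{\tilde h}B=A(\kappa,\min(h,\tilde h)).
\end{equation}
They are bounded and Lipschitz on $(-\infty,C]^2$, a convex set that contains all the arguments that occur. Expand $B$ to second order at $(H,\tilde H)$. By \eqref{moments}, the remainder contributes $\oo(N^{3/2})$. The mixed term contributes $\oo(N\,|\E\xi\,\E\tilde\xi|)=\oo(N)$. In the other terms we insert $\E\xi=H_1+\oo(N^{-1/4})$ and $\E\xi^2=N\sigma^2+\oo(N^{3/4})$, and likewise for $\tilde\xi$.
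\end{proof}

\subsection{The Navier--Stokes correlation function}

The next lemma identifies the functionals in \eqref{covhom} with the solution of \eqref{NS}. Suppose that the gas is homogeneous, and put
\[
W=NW_0+W_1,\qquad d_{x,t}=(g_{x,t})^{\dr}=-\gamma(x-vt).
\]

\begin{lemma}\label{second}
Let $\phi\in L^\infty(I)$ be real and let $\Gamma\in C_c^\infty(\R)$. Then $s\mapsto\int\Gamma''(x)W(d_{x,t}+s\phi)\dd x$ is twice continuously differentiable, and
\[
\frac{\mathrm d^2}{\mathrm ds^2}\Big|_{s=0}\int\Gamma''(x)W(d_{x,t}+s\phi)\dd x=N\int\Gamma(x)S_N[\phi](x,t)\dd x+\oo(N^{-1}).
\]
The error is uniform for bounded $t$ and for $\Gamma$ in bounded subsets of $C_c^\infty(\R)$.
\end{lemma}

\begin{proof}
Put $\alpha=vt+s\phi/\gamma$, so that $d_{x,t}+s\phi=-\gamma(x-\alpha)$. The integral equals
\[
N\int\rho\gamma^2J_0(\alpha)\dd\kappa+\frac18\iint\rho\rho'(T^{\dr})^2J_1(\alpha,\alpha')\dd\kappa\dd\kappa',
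\]
where $J_0(\alpha)=\frac1{12}\int\Gamma''(x)|x-\alpha|^3\dd x$ and $J_1(\alpha,\alpha')=\int\Gamma''(x)|x-\alpha||x-\alpha'|\dd x$. These are $C^2$ functions, with $J_0''=\Gamma$ and
\[
\partial_\alpha^2J_1=2|\alpha-\alpha'|\,\Gamma''(\alpha),\qquad
\partial_\alpha\partial_{\alpha'}J_1=-2|\alpha-\alpha'|\int_0^1\Gamma''(r\alpha+(1-r)\alpha')\dd r .
\]
By symmetry in $\kappa$ and $\kappa'$, the second derivative at $s=0$ is
\begin{align}
N\int\rho\phi^2\,\Gamma(vt)\dd\kappa+\frac{|t|}2\iint&\rho\rho'|v-v'|(T^{\dr})^2\notag\\
&\times\Bigl[\frac{\phi^2}{\gamma^2}\Gamma''(vt)-\frac{\phi\phi'}{\gamma\gamma'}\int_0^1\Gamma''\bigl((rv+(1-r)v')t\bigr)\dd r\Bigr]\dd\kappa\dd\kappa'.\label{explicit}
\end{align}
The operator in \eqref{DBD} acts by
\[
(\D\phi)(\kappa)=\frac1\gamma\int\rho'|v-v'|(T^{\dr})^2\Bigl(\frac\phi\gamma-\frac{\phi'}{\gamma'}\Bigr)\dd\kappa',
\]
and it is bounded by Schur's test. Put $\varepsilon=p^2|t|/(2N)$. Since $\D\ge0$, Duhamel's formula gives, in operator norm,
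\[
\e^{-\ii ptv-\varepsilon\D}=\e^{-\ii ptv}-\varepsilon\int_0^1\e^{-\ii ptrv}\,\D\,\e^{-\ii pt(1-r)v}\dd r+\oo(\varepsilon^2).
\]
Thus $N\langle\phi,\e^{-\ii ptv-\varepsilon\D}\phi\rangle_\rho$ equals \eqref{explicit} with $\Gamma(x)=\e^{-\ii px}$, up to $\oo(p^4t^2/N)$. Fourier inversion proves the lemma.
\end{proof}

\section{Proofs of the main results}\label{sec5}

\subsection{Proof of Theorem \ref{thm1}}

Put $M_1=\vartheta H_1+\frac12\vartheta_h\sigma^2$. By \eqref{Qexact}, \eqref{EA} and Proposition \ref{orderone},
\[
\E\,Q_f(Ng)=\int f(NM+M_1)\dd\kappa+\oo(N^{-1/4}).
\]
The definition of $H_1$ is equivalent to $H_1=\frac12R-TM_1$. Hence $(1+\vartheta T)M_1=\psi$, and so $\int fM_1=\int f^{\dr}\psi$. This proves \eqref{mean}.

By \eqref{charges}, the sum in \eqref{meanmass} equals $2\int_n^{n+1}Q_\kappa(Ng_{s/N,t})\dd s$, where $Q_\kappa$ means $Q_f$ with $f(\kappa)=\kappa$. Apply \eqref{mean} and the midpoint rule. Since $\partial_x^2M$ and $\partial_x(\gamma\psi)$ are uniformly bounded, we obtain \eqref{meanmass}.

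For \eqref{kinetic1}, put $\rho_1=-\partial_xM_1$ and $j_1=\partial_tM_1$. We have $(\partial_t+v\partial_x)H=0$, and therefore $(\partial_t+v\partial_x)\vartheta=0$. Applying $\partial_t+v\partial_x$ to $(1+\vartheta T)M_1=\psi$ gives
\[
(1+\vartheta T)j_1-v(1+\vartheta T)\rho_1=(\partial_t+v\partial_x)\psi .
\]
Since $\kappa-T\rho=\gamma$ and $\Omega+Tj=-\gamma v$, the coefficient of $N^{-1}$ on the left of \eqref{kinetic1} is $\gamma$ times this expression. The coefficient of $N^0$ vanishes by \eqref{kinetic}. \qed

\subsection{Proof of Theorem \ref{thm2}}

We have $\|I_2(k_2)\|_2\le CN$. By Proposition \ref{chaos} and the orthogonality of chaoses,
\[
\Cov\bigl(F(Ng),F(N\tilde g)\bigr)=\int k_1\tilde k_1\dd\mu+\frac12\iint k_2\tilde k_2\dd\mu\dd\mu+\oo(N^{7/4}).
\]
Proposition \ref{first} evaluates the first term. In the second we use $\int\chi\tilde\chi\,\nu(\kappa,y/N)\dd y=Nm(\kappa)$. This gives \eqref{cov}. \qed

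\subsection{Proof of Theorem \ref{thm3}}

\paragraph{Proof of (1)}
On $\mathcal U$ the functions $H$, $M$ and $\sigma^2$ are affine in $g$, and
\[
H-\tilde H=d,\qquad M-\tilde M=\vartheta d,\qquad \vartheta_h=0,\qquad H_1=\tilde H_1=\tfrac12R^{\dr}.
\]
Write $\equiv$ for equality modulo polynomials of total degree at most three in $(g,\tilde g)$.

Split the integral defining $B$ at a fixed point of $J_\kappa$. For $-h,-\tilde h\in J_\kappa$, this shows that $B$ is $\frac1{12}\vartheta|h-\tilde h|^3$ plus a cubic polynomial in $(h,\tilde h)$. Hence
\[
\int B\dd\kappa\equiv W_0(d),\qquad \int H_1(\partial_h+\partial_{\tilde h})B\dd\kappa\equiv0 .
\]
By \eqref{d2B} and the identity $s_+=\frac12(|s|+s)$,
\[
\frac12\int\bigl(\sigma^2\partial_h^2B+\tilde\sigma^2\partial_{\tilde h}^2B\bigr)\dd\kappa\equiv\frac14\int\vartheta|d|\,(\sigma^2+\tilde\sigma^2)\dd\kappa .
\]
Finally $m=\frac12(M+\tilde M)-\frac12\vartheta|d|$, so the definition of $\sigma^2$ gives
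\[
\frac12\iint(T^{\dr})^2mm'\dd\kappa\dd\kappa'\equiv W_1(d)-\frac14\int\vartheta|d|\,(\sigma^2+\tilde\sigma^2)\dd\kappa .
\]
The terms containing $\sigma^2+\tilde\sigma^2$, which depend on the distant part of the gas, cancel. Now \eqref{covhom} follows from \eqref{cov}.

\paragraph{Proof of (2)}
By \eqref{localmass} and summation by parts, $\mathfrak m(G,t)=2\sum_nc_nF(Ng_{n/N,t})$, where
\[
c_n=G(\tfrac{n+1}N)-2G(\tfrac nN)+G(\tfrac{n-1}N)=N^{-2}G''(\tfrac nN)+\oo(N^{-4}).
\]
There are $\oo(N)$ nonzero weights, and for large $N$ they correspond to points of $U$. Insert \eqref{covhom} into the covariance. The weights annihilate affine functions of $n$, and each monomial of $P_N$ has degree at most one in $g$ or in $\tilde g$. So $P_N$ contributes exactly zero. The error term contributes $\oo(N^{2}N^{-4}N^{7/4})=\oo(N^{-1/4})$.

As functions of $x$, $W_0(d_{x,t})$ is $C^2$ and $W_1(d_{x,t})$ is locally Lipschitz. Replacing the sums by integrals therefore costs $\oo(N^{-1})$. With $\Gamma(x)=\int G(x+\tilde x)\tilde G(\tilde x)\dd\tilde x$, we obtain
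\[
\Cov\bigl(\mathfrak m(G,t),\mathfrak m(\tilde G,\tilde t)\bigr)=4\int\partial_x^4\Gamma(x)\,W(d_{x,t-\tilde t})\dd x+\oo(N^{-1/4}).
\]
Since $d_{x-s,t}=d_{x,t}+s\gamma$, the main term is the second derivative in Lemma \ref{second} with $\phi=2\gamma$. This proves (2).

\paragraph{Proof of (3)}
By \eqref{localmom}, integration by parts in $t$ and summation by parts in $n$,
\[
\mathfrak p(G)=\int\sum_nc_n(t)F(Ng_{n/N,t})\dd t,
\]
where
\[
c_n(t)=\frac1N\Bigl[\partial_tG(\tfrac{n+1/2}N,t)-\partial_tG(\tfrac{n-1/2}N,t)\Bigr]=N^{-2}\partial_x\partial_tG(\tfrac nN,t)+\oo(N^{-4}).
\]
These weights annihilate affine functions of $(n,t)$. Let $\Gamma(x,t)=\iint G(x+\tilde x,t+\tilde t)\tilde G(\tilde x,\tilde t)\dd\tilde x\dd\tilde t$. The argument used for (2) gives
\[
\Cov\bigl(\mathfrak p(G),\mathfrak p(\tilde G)\bigr)=\iint\partial_x^2\partial_t^2\Gamma(x,t)\,W(d_{x,t})\dd x\dd t+\oo(N^{-1/4}).
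\]
We have $d_{x,t+s}=d_{x,t}+s\gamma v$. Move the two $t$-derivatives onto $W$ and apply Lemma \ref{second} with $\phi=\gamma v$. This proves the expansion in (3).

It remains to prove the inequality in \eqref{visc}. By \eqref{positive}, $\gamma>0$ and $T^{\dr}>0$. If the integral vanished, $v$ would equal a constant $v_0$ almost everywhere on $\{\rho>0\}$. The second equation in \eqref{kinetic} would then give $\kappa v_0+2\sinh\kappa=0$ almost everywhere on that set. This is impossible on a set of positive measure. \qed

\begin{remark}
Sections \ref{sec3} and \ref{sec4} use the model only through Proposition \ref{insert}, the integrability of $T$, and Appendix \ref{appB}. For KdV one takes
\[
\tau=\det\Bigl(\delta_{jk}+\e^{(y_j+y_k)/2}\frac{2\sqrt{\kappa_j\kappa_k}}{\kappa_j+\kappa_k}\Bigr),\qquad T(\kappa,\kappa')=2\ln\Bigl|\frac{\kappa+\kappa'}{\kappa-\kappa'}\Bigr| .
\]
Proposition \ref{insert} then holds with $c=1$ and $X=X_+$, in the Hardy space of a half-plane. Convexity follows from the analogue of \eqref{subset}, whose terms are positive. Hence \eqref{mean}, \eqref{cov} and \eqref{covhom} also hold for the KdV soliton gas.
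\end{remark}

\appendix

\section{Calculus for Poisson processes}\label{appA}

Let $\omega$ be a Poisson process with finite diffuse intensity $\mu$. The facts \eqref{mecke}--\eqref{poincare} can be found in \cite{La,LP}. The Mecke formula states that, for $u\ge0$,
\begin{equation}\label{mecke}
\E\sum_{a_1,\dots,a_k\in\omega\ \text{distinct}}u(a_1,\dots,a_k;\omega\setminus\{a_1,\dots,a_k\})=\E\int u(a_1,\dots,a_k;\omega)\,\mu(\mathrm da_1)\cdots\mu(\mathrm da_k).
\end{equation}
The Skorokhod integral
\begin{equation}\label{skor}
\delta(u)=\sum_{a\in\omega}u(a;\omega\setminus\{a\})-\int u(a;\omega)\,\mu(\mathrm da)
\end{equation}
has mean zero. If $u$ and $Du$ are square integrable, then
\begin{equation}\label{iso}
\E\,\delta(u)^2=\E\int u^2\dd\mu+\E\iint D_bu(a)\,D_au(b)\,\mu(\mathrm da)\mu(\mathrm db).
\end{equation}
For deterministic $k$ we write $I_1(k)=\delta(k)$. Then $D_aI_1(k)=k(a)$, $\E[XI_1(k)]=\int k\,\E D_aX\dd\mu$ for square integrable $X$, and
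\begin{equation}\label{fourth}
\E I_1(k)^4=3\Bigl(\int k^2\dd\mu\Bigr)^2+\int k^4\dd\mu .
\end{equation}
For symmetric $k\in L^2(\mu\otimes\mu)$, the double integral $I_2(k)$ is orthogonal to the constants and to all $I_1(k')$. It satisfies $D_aI_2(k)=2I_1(k(a,\cdot))$ and $\E I_2(k)I_2(\tilde k)=2\iint k\tilde k\dd\mu\dd\mu$. The Poincar\'e inequality is
\begin{equation}\label{poincare}
\Var X\le\E\int(D_aX)^2\,\mu(\mathrm da).
\end{equation}

Finally, let $P$ and $\hat P$ be Poisson laws whose intensities have integrable densities $\lambda$ and $\hat\lambda$, and put $\Delta^2=\int(\sqrt\lambda-\sqrt{\hat\lambda})^2$. Summing over the number of points gives $\int\sqrt{\mathrm dP\,\mathrm d\hat P}=\e^{-\Delta^2/2}$. So the Hellinger distance between the laws is at most $\Delta$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{hellinger}
\Bigl|\int X\dd P-\int X\dd\hat P\Bigr|\le\Delta\bigl(\|X\|_{L^2(P)}+\|X\|_{L^2(\hat P)}\bigr).
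\end{equation}

\section{Unique solvability of equation \eqref{euler} and the dressing}\label{appB}

The kernel $T$ is twice the Green function $\mathcal G(z,z')=\ln|(1-z\bar z')/(z-z')|$ of the unit disc, evaluated at $z=\e^{-\kappa}$ and $z'=\e^{-\kappa'}$. So $T$ is a nonnegative operator on $L^2(I)$, and it maps $L^2(I)$ compactly into $C(I)$. For measurable $\theta$ with $0\le\theta\le C_0$,
\[
(1+T\theta)^{-1}=1-T\sqrt\theta\,\bigl(1+\sqrt\theta\,T\sqrt\theta\bigr)^{-1}\sqrt\theta ,
\]
and the middle factor has norm at most one. Therefore
\begin{equation}\label{resolvent}
\bigl|\bigl((1+T\theta)^{-1}u\bigr)(\kappa)-u(\kappa)\bigr|\le C\|u\|_{L^2(I)},
\end{equation}
with $C$ depending only on $C_0$ and $I$. The same formula shows that $T^{\dr}$ is symmetric and that $T-T^{\dr}$ is bounded.

The map $u\mapsto-TA(\cdot,g+u)$ is continuous on $C(I)$ and has relatively compact range. Schauder's theorem gives a fixed point $u$, and $H=g+u$ solves \eqref{euler}. Two solutions, for $g$ and $\tilde g$, satisfy $(1+T\theta)(H-\tilde H)=g-\tilde g$, where $\theta$ is a secant slope of $A$. This gives uniqueness. With \eqref{resolvent} it also gives $|H_g-H_0|\le|g|+C\|g\|_{L^2(I)}$. Expanding $A$ at $H_0$ and using \eqref{resolvent} once more, we find
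\begin{equation}\label{perturb}
|M_g-M_0-\vartheta g^{\dr}|\le C\bigl(g^2+\|g\|_{L^4(I)}^2\bigr),
\end{equation}
where $\vartheta$ and the dressing are taken at $g=0$. By the implicit function theorem in $L^\infty(I)$, $H$ and $M$ are $C^2$ in $(x,t)$, while $\vartheta$, $\vartheta_h$, $\gamma$, $R$ and $\sigma^2$ are $C^1$. By \eqref{resolvent}, these derivatives are uniformly bounded.

Positivity of $\gamma$ and $T^{\dr}$ comes from the following estimate \cite{GH}. Let $\pi$ be a positive measure, compactly supported in the disc, with bounded continuous Green potential. Let $\mathcal G^\pi$ be the perturbed Green function, which solves $\mathcal G^\pi(z,z')+\int\mathcal G(z,\zeta)\mathcal G^\pi(\zeta,z')\pi(\mathrm d\zeta)=\mathcal G(z,z')$. Then
\[
\mathcal G^\pi(z,z')\ge\mathcal G(z,z')\exp\Bigl(-\frac1{\mathcal G(z,z')}\int\mathcal G(z,\zeta)\mathcal G(\zeta,z')\,\pi(\mathrm d\zeta)\Bigr).
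\]
This is Jensen's inequality applied to the Feynman--Kac formula for Brownian motion conditioned to end at $z'$. Let $\pi$ be the image of $2\vartheta\dd\kappa$ under $\kappa\mapsto\e^{-\kappa}$. Then $T^{\dr}=2\mathcal G^\pi$, and $\gamma=\mathcal G^\pi(\cdot,0)$ because $\mathcal G(\e^{-\kappa},0)=\kappa$. Hence
\begin{equation}\label{positive}
T^{\dr}>0,\qquad \gamma\ge\kappa\exp\bigl(-\kappa^{-1}T(\vartheta\kappa)\bigr)\ge c>0 .
\end{equation}

\begin{thebibliography}{99}\small

\bibitem{AL} M. J. Ablowitz and J. F. Ladik, Nonlinear differential-difference equations and Fourier analysis, \textit{J. Math. Phys.} \textbf{17} (1976), 1011--1018.

\bibitem{Ag} A. Aggarwal, Effective velocities in the Toda lattice, arXiv:2503.11407.

\bibitem{AN1} A. Aggarwal and M. Nicoletti, Fluctuations for the Toda lattice, arXiv:2604.14346.

\bibitem{AN2} A. Aggarwal and M. Nicoletti, Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.

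\bibitem{BS} C. Boldrighini and Yu. M. Suhov, One-dimensional hard-rod caricature of hydrodynamics: ``Navier--Stokes correction'' for local equilibrium initial states, \textit{Comm. Math. Phys.} \textbf{189} (1997), 577--590.

\bibitem{BDE} T. Bonnemain, B. Doyon and G. El, Generalized hydrodynamics of the KdV soliton gas, \textit{J. Phys. A} \textbf{55} (2022), 374004.

\bibitem{CFWYZ} M. Chen, E. Fan, Z. Wang, Y. Yang and L. Zhang, A dense focusing Ablowitz--Ladik soliton gas and its asymptotics, arXiv:2603.16696.

\bibitem{DBD1} J. De Nardis, D. Bernard and B. Doyon, Hydrodynamic diffusion in integrable systems, \textit{Phys. Rev. Lett.} \textbf{121} (2018), 160603.

\bibitem{DBD2} J. De Nardis, D. Bernard and B. Doyon, Diffusion in generalized hydrodynamics and quasiparticle scattering, \textit{SciPost Phys.} \textbf{6} (2019), 049.

\bibitem{Do1} B. Doyon, Diffusion and superdiffusion from hydrodynamic projections, \textit{J. Stat. Phys.} \textbf{186} (2022), 25.

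\bibitem{Do2} B. Doyon, Where solitons are in a KdV soliton gas, arXiv:2605.18093.

\bibitem{El} G. A. El, The thermodynamic limit of the Whitham equations, \textit{Phys. Lett. A} \textbf{311} (2003), 374--383.

\bibitem{EK} G. A. El and A. M. Kamchatnov, Kinetic equation for a dense soliton gas, \textit{Phys. Rev. Lett.} \textbf{95} (2005), 204101.

\bibitem{FO} P. A. Ferrari and S. Olla, Macroscopic diffusive fluctuations for generalized hard rods dynamics, \textit{Ann. Appl. Probab.} \textbf{35} (2025).

\bibitem{GGJM} M. Girotti, T. Grava, R. Jenkins and K. T.-R. McLaughlin, Rigorous asymptotics of a KdV soliton gas, \textit{Comm. Math. Phys.} \textbf{384} (2021), 733--784.

\bibitem{GGJMM} M. Girotti, T. Grava, R. Jenkins, K. T.-R. McLaughlin and A. Minakov, Soliton versus the gas: Fredholm determinants, analysis, and the rapid oscillations behind the kinetic equation, \textit{Comm. Pure Appl. Math.} \textbf{76} (2023), 3233--3299.

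\bibitem{GGMN} M. Girotti, T. Grava, K. T.-R. McLaughlin and J. Najnudel, Law of large numbers and central limit theorem for random sets of solitons of the focusing nonlinear Schr\"odinger equation, arXiv:2411.17036.

\bibitem{GHKV} S. Gopalakrishnan, D. A. Huse, V. Khemani and R. Vasseur, Hydrodynamics of operator spreading and quasiparticle diffusion in interacting integrable systems, \textit{Phys. Rev. B} \textbf{98} (2018), 220303.

\bibitem{GH} A. Grigor'yan and W. Hansen, Lower estimates for a perturbed Green function, \textit{J. Anal. Math.} \textbf{104} (2008), 25--58.

\bibitem{Hi} R. Hirota, Exact $N$-soliton solution of nonlinear lumped self-dual network equations, \textit{J. Phys. Soc. Japan} \textbf{35} (1973), 289--294.

\bibitem{HBDD} F. H\"ubner, L. Biagetti, J. De Nardis and B. Doyon, Diffusive hydrodynamics from long-range correlations, \textit{Phys. Rev. Lett.} \textbf{134} (2025), 187101.

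\bibitem{HD} F. H\"ubner and B. Doyon, A new quadrature for the generalized hydrodynamics equation and absence of shocks in the Lieb--Liniger model, arXiv:2406.18322.

\bibitem{La} G. Last, Stochastic analysis for Poisson processes, in \textit{Stochastic Analysis for Poisson Point Processes} (G. Peccati and M. Reitzner, eds.), Springer, 2016, 1--36.

\bibitem{LP} G. Last and M. Penrose, \textit{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{MP} G. Mazzuca and M. Piorkowski, Global asymptotics of a Toda soliton condensate with random scattering data, arXiv:2611.12748.

\bibitem{MDY} M. Medenjak, J. De Nardis and T. Yoshimura, Diffusion from convection, \textit{SciPost Phys.} \textbf{9} (2020), 075.

\bibitem{Sp1} H. Spohn, Hydrodynamical theory for equilibrium time correlation functions of hard rods, \textit{Ann. Phys.} \textbf{141} (1982), 353--364.

\bibitem{Sp2} H. Spohn, \textit{Hydrodynamic Scales of Integrable Many-Body Systems}, World Scientific, 2024.

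\bibitem{Z} V. E. Zakharov, Kinetic equation for solitons, \textit{Sov. Phys. JETP} \textbf{33} (1971), 538--541.

\end{thebibliography}
\end{document}
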